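\documentclass[reqno,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,mathrsfs,microtype}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{othertheorem}{Theorem}
\renewcommand{\theothertheorem}{\Alph{othertheorem}}
\theoremstyle{remark}\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\Sn}{\mathbb S^n}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\sJ}{\mathsf J}

\title[Sharp Szeg\H{o} inequalities on spheres]{Sharp Szeg\H{o} inequalities of every order\\ on even-dimensional spheres}
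\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 26D10, 53C18; Secondary 47B35, 53C28, 32W20}
\keywords{Beckner--Onofri inequality, Toeplitz determinant, Paneitz operator, twistor space, $\sigma_k$-curvature}

\begin{document}

\begin{abstract}
The Lebedev--Milin inequality is the first of Szeg\H{o}'s sequence of sharp inequalities for Toeplitz determinants. We place Beckner's inequality on $\mathbb S^n$, $n\ge4$ even, at the head of such a sequence. The $m$-th determinant is formed from the moments of $e^u$ through degree $m$, and we prove that the optimal energy coefficient is $\frac1{n+m}$. For $n=4$, $n=6$ and all sufficiently large even $n$, the inequality holds for every $m$ with no additive constant, its extremals are the conformal factors, and it is stable with a constant independent of $m$. In the finitely many remaining even dimensions we obtain the optimal coefficient with an additive constant. The proof identifies the $\sigma_{n/2}$-curvature with a complex Monge--Amp\`ere measure on twistor space, applies Berman's determinant inequality there, and compares the resulting fully nonlinear energy with Beckner's energy on logarithmic potentials.
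\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

On the circle, the sharp exponential inequality comes with a sharp refinement for every order of moments. We start from this classical fact. Throughout, functions on the sphere are real valued, $\mathrm dx$ is the probability surface measure on $(\Sn,g_0)$, and $\bar u=\int u\dd x$. Let $P_n$ be the critical conformal operator, which multiplies spherical harmonics of degree $l$ by $l(l+1)\cdots(l+n-1)$, and put
\[
E(u)=\frac1{2(n-1)!}\int_{\Sn}uP_nu\dd x .
\]

\begin{othertheorem}[Szeg\H{o}; see \cite{GS,Widom}]\label{thm:szego}
Let $u\in H^{1/2}(\mathbb S^1)$, and let $G_m(u)$ be the Toeplitz matrix of $e^u$ of size $m+1$. Then, for every $m\ge0$,
\begin{equation}\label{eq:szego}
\frac1{m+1}\log\det G_m(u)\le\bar u+\frac{E(u)}{1+m}.
\end{equation}
\end{othertheorem}

The case $m=0$ is the Lebedev--Milin inequality. As Widom \cite{Widom} observed, the other cases contain its sharp improvements under vanishing moments. The first member of the sequence is known on every sphere.

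\begin{othertheorem}[Onofri \cite{Onofri} for $n=2$; Beckner \cite{Beckner}]\label{thm:beckner}
For $u\in H^{n/2}(\Sn)$,
\begin{equation}\label{eq:beckner}
\log\int_{\Sn}e^u\dd x\le\bar u+\frac{E(u)}n,
\end{equation}
with equality exactly for $u=c-n\log(1-a\cdot x)$, $|a|<1$.
\end{othertheorem}

The search for the later members has followed two lines. One imposes moment conditions. If $e^u$ has barycenter zero, the coefficient $\frac1n$ in \eqref{eq:beckner} improves to $\frac1{2n}$. This conjecture of Chang and Yang was proved by Gui and Moradifam \cite{GM} for $n=2$ and by Gui, Li, Wei and Ye \cite{GLWY} for $n\ge3$. Chang and Hang \cite{CH} obtained almost sharp inequalities under conditions of higher order.

The other line imposes no condition and puts the moments into the inequality, as \eqref{eq:szego} does. On $\mathbb S^2$, Chang and Gui \cite{CG} proved a counterpart of the case $m=1$. The whole sequence on $\mathbb S^2=\mathbb{CP}^1$, for Gram determinants of holomorphic polynomials, is a theorem of Berman \cite[Corollary~3]{Berman}, which settled a conjecture of Fang \cite{Fang}. Okikiolu \cite{Okikiolu} found asymptotic versions of Szeg\H{o}'s theorem on $\mathbb S^2$ and $\mathbb S^3$, for a different determinant. On $\mathbb S^4$, Gui, Hu and Xie \cite{GHX} proved the case $m=1$ for axially symmetric functions.

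Recently Li and Sun \cite{LS} connected the two lines on the CR sphere $\mathbb S^{2N-1}$. From their sharp centered inequality they deduced sharp bounds for holomorphic Gram determinants of degree at most $N$. Their argument carries over to $\Sn$, where it reaches the orders $m\le n$; see Remark~\ref{rem:low}. It cannot go further, because the centered inequality gains only a factor of two, whereas the gain in \eqref{eq:szego} grows without bound.

In this paper we prove inequalities of all orders on even-dimensional spheres. To our knowledge, no complete sequence of this kind was known on any sphere of dimension greater than two.

\subsection{Sharp determinant inequalities of every order}

From now on $n=2k$. Let $\gamma_0,\dots,\gamma_n$ be anticommuting Hermitian matrices of square $I$ on $\Sigma=\mathbb C^{2^k}$, and write $\gamma(b)=\sum b_i\gamma_i$ for $b\in\mathbb R^{n+1}$. Then $\Sigma$ is the spin representation of $\Spin(n+1)$. The orbit $Z\subset\mathbb P(\Sigma)$ of a highest weight line is the variety of pure spinors, or \emph{twistor space} of $\Sn$. It fibers over the sphere by
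\begin{equation}\label{eq:pi}
\pi:Z\to\Sn,\qquad b\cdot\pi([z])=\frac{\langle\gamma(b)z,z\rangle}{|z|^2}.
\end{equation}
Inner products are linear in the first argument. For $n=2$ the map $\pi$ identifies $\mathbb{CP}^1$ with $\mathbb S^2$. For $n=4$ it is the standard fibration $\mathbb{CP}^3\to\mathbb{HP}^1=\mathbb S^4$; see \cite{AHS}.

Let $\tau$ be the invariant probability measure on $Z$. Let $\mathscr H_m$ be the space of homogeneous polynomials of degree $m$ on $\Sigma$, restricted to the cone over $Z$, and let $d_m=\dim\mathscr H_m$. Thus $d_m=\binom{m+3}3$ when $n=4$. Define
\begin{equation}\label{eq:gram}
G_m(u)_{ij}=\int_Z\frac{p_i(z)\overline{p_j(z)}}{|z|^{2m}}\,e^{u\circ\pi}\dd\tau,
\qquad
\Psi_m(u)=\frac1{d_m}\log\det G_m(u),
\end{equation}
where $(p_i)$ is any basis of $\mathscr H_m$ with $G_m(0)=I$. The entries of $G_m(u)$ are linear combinations of the moments of $e^u$ of degree at most $m$ (Lemma~\ref{lem:moments}). The first two functionals are
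\begin{equation}\label{eq:first}
\Psi_0(u)=\log\int e^u\dd x,\qquad
\Psi_1(u)=\frac12\log\bigg[\Big(\int e^u\dd x\Big)^2-\Big|\int xe^u\dd x\Big|^2\bigg],
\end{equation}
which are those of Beckner and of Chang and Gui. For $n=2$, $\Psi_m$ is the functional of Fang and Berman.

Our main result is the following.

\begin{theorem}\label{thm:main}
There is an absolute constant $n_0$ with the following property. Let $n=4$, $n=6$, or let $n\ge n_0$ be even. Then for every integer $m\ge0$ and every $u\in H^{n/2}(\Sn)$,
\begin{equation}\label{eq:main}
\Psi_m(u)\le\bar u+\frac{E(u)}{n+m}.
\end{equation}
Equality holds if and only if
\begin{equation}\label{eq:extremals}
u(x)=c-(n+m)\log(1-a\cdot x),\qquad c\in\mathbb R,\quad |a|<1 .
\end{equation}

In every even dimension $n\ge4$, inequality \eqref{eq:main} holds after adding $(n+m)C_n$ to its right-hand side, where $C_n$ depends only on $n$. The coefficient $\frac1{n+m}$ cannot be lowered, whatever additive constant is allowed.
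\end{theorem}

For the Paneitz operator, \eqref{eq:main} reads
\[
\Psi_m(u)\le\bar u+\frac1{12(m+4)}\int_{\mathbb S^4}\big((\Delta u)^2+2|\nabla u|^2\big)\dd x,\qquad m=0,1,2,\dots
\]

\begin{remark}
We do not decide whether one can take $C_n=0$ in the finitely many even dimensions $8\le n<n_0$, and we do not estimate $n_0$. Odd dimensions are not treated. If $e^u$ is orthogonal to the spherical harmonics of degrees $1,\dots,m$, then $\Psi_m(u)=\log\int e^u\dd x$, so \eqref{eq:main} improves the coefficient in \eqref{eq:beckner} to $\frac1{n+m}$. The optimality in Theorem~\ref{thm:main} concerns the determinant inequality. We do not determine the best coefficient under these constraints.
\end{remark}

\subsection{Stability uniform in the order}

To compare different orders, write $u=(n+m)w$ and set
\[
\cL_m(w)=\frac{\Psi_m((n+m)w)}{n+m},\qquad \cB(w)=\bar w+E(w),\qquad w_a=-\log(1-a\cdot x).
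\]
Then \eqref{eq:main} says that $\cL_m\le\cB$, and neither the right-hand side nor the set of extremals depends on $m$. The deficit controls the distance to this set in the full energy norm.

\begin{theorem}\label{thm:stability}
For every even $n\ge4$ there are $c_n>0$ and $C_n\ge0$ such that
\begin{equation}\label{eq:stability}
\cB(w)-\cL_m(w)\ge c_n\inf_{|a|<1}E(w-w_a)-C_n
\end{equation}
for all $m\ge0$ and all $w\in H^{n/2}(\Sn)$. If $n=4$, $n=6$ or $n\ge n_0$, then one can take $C_n=0$.
\end{theorem}

Stability for $n=2$ and $m=1$ was studied by Ghosh and Karmakar \cite{GK}.

\subsection{A fully nonlinear inequality and a point process}

The Schouten tensor of $e^{2w}g_0$ is
\[
A_w=\tfrac12g_0-\nabla^2w+\mathrm dw\otimes\mathrm dw-\tfrac12|\nabla w|^2g_0 .
\]
Let $\sigma_k$ denote the $k$-th elementary symmetric function of the eigenvalues with respect to $g_0$, and define
\begin{equation}\label{eq:V}
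\mathrm d\nu_w=\binom nk^{-1}\sigma_k(2A_w)\dd x,\qquad
\cV(w)=\int_0^1\int_{\Sn}w\dd\nu_{rw}\dd r .
\end{equation}
This is the $\sigma_{n/2}$-energy of Chang and Yang \cite{CY03} and of Brendle and Viaclovsky \cite{BV}. It bounds all the determinants in every even dimension.

\begin{theorem}\label{thm:nonlinear}
Let $n\ge2$ be even, let $w$ be smooth, and suppose that $e^{2w}g_0$ has nonnegative sectional curvature. Then
\begin{equation}\label{eq:nonlinear}
\cL_m(w)\le\cV(w)\qquad\text{for every }m\ge0 .
\end{equation}
Equality holds for $w=c+w_a$.
\end{theorem}

For $m=0$ an inequality of this form is due to Chang and Yang \cite{CY03}. Gursky and Streets \cite{GuSt} discovered a formal analogy between $\sigma_2$-geometry on four-manifolds and K\"ahler geometry. The proof of Theorem~\ref{thm:nonlinear} shows that on the sphere $\cV$ is, up to sign, the restriction of an actual Monge--Amp\`ere energy.

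Theorem~\ref{thm:szego} is also a Gaussian bound for the eigenvalues of a random unitary matrix, and Theorem~\ref{thm:main} has a similar meaning. Choose $d_m$ points $[z_j]\in Z$, $|z_j|=1$, with joint density $|\det(p_i(z_j))|^2/d_m!$ with respect to $\tau^{\otimes d_m}$, and put $x_j=\pi([z_j])$.

\begin{corollary}\label{cor:process}
Let $n=4$, $n=6$, or let $n\ge n_0$ be even. For every $m\ge0$, every nonconstant $u\in H^{n/2}(\Sn)$ and every $t>0$,
\[
\mathbb P\bigg(\frac1{d_m}\sum_{j=1}^{d_m}u(x_j)-\bar u\ge t\bigg)\le\exp\bigg(-\frac{(n+m)d_m\,t^2}{4E(u)}\bigg).
\]
\end{corollary}

The proof has three steps. We first compute the complex Hessian of $w\circ\pi$ and find that it is governed by $A_w$. Theorem~\ref{thm:nonlinear} then follows from Berman's inequality for homogeneous line bundles, which rests on Berndtsson's convexity theorem. Next, convexity of $\cL_m$ reduces arbitrary functions to logarithmic potentials of centered probability measures. These always have nonnegative sectional curvature. Finally we compare $\cV$ with $E$ on such potentials. When $n=2$ the two agree. For $n=4,6$ their difference is a curvature integral, whose sign we determine. For $n\ge8$ we test with slightly more than half of the potential. Centering bounds the resulting nonlinear weights by averages of cylindrical ones, and sharp Hardy--Rellich inequalities finish the estimate.

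\medskip

Section~\ref{sec:reduction} proves Theorem~\ref{thm:nonlinear} and carries out the reduction. Section~\ref{sec:comparison} compares the energies. Section~\ref{sec:proofs} derives Theorems~\ref{thm:main} and~\ref{thm:stability} and Corollary~\ref{cor:process}.

\section{Twistor space and reduction to potentials}\label{sec:reduction}

\subsection{Preliminaries}

We use the following standard facts about pure spinors; see \cite[Chapter~IV, \S9]{LM} and the Borel--Weil theorem. The space $Z\cong SO(n+1)/U(k)$ is a complex submanifold of $\mathbb P(\Sigma)$ of dimension $N=k(k+1)/2$, with canonical bundle $K_Z=\mathcal O(-n)$. The space $\mathscr H_m=H^0(Z,\mathcal O(m))$ is irreducible with highest weight $(\frac m2,\dots,\frac m2)$. For $[z]\in Z$, $|z|=1$, there are a point $x\in\Sn$ and an orthogonal complex structure $J$ on $x^\perp$ such that
\begin{equation}\label{eq:pure}
\gamma(x)z=z,\qquad \gamma(Je)z=i\gamma(e)z\quad(e\perp x).
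\end{equation}
For $e\perp x$, the matrix $\gamma(e)$ interchanges the two eigenspaces of $\gamma(x)$. Hence $\pi([z])=x$. The stabilizer $\Spin(n)$ of $x$ acts transitively on $\pi^{-1}(x)$, and acts on $J$ by conjugation. Since $\Rea\langle\gamma(e)z,\gamma(b)z\rangle=e\cdot b$, it follows from \eqref{eq:pure} that
\begin{equation}\label{eq:product}
\langle\gamma(e)z,\gamma(b)z\rangle=e\cdot b-i\,Je\cdot b\qquad(e,b\perp x).
\end{equation}

Identify the tangent space of $\mathbb P(\Sigma)$ at $[z]$ with $z^\perp$. The Lie algebra of $\Spin(n+1)$ is spanned by the products $\gamma(b)\gamma(b')$ with $b\perp b'$. Therefore
\begin{equation}\label{eq:tangent}
T_{[z]}Z=\{\gamma(e)z:e\perp x\}\oplus W,
\end{equation}
where $W$ is spanned by the projections to $z^\perp$ of the vectors $\gamma(e)\gamma(e')z$, $e,e'\perp x$. The two summands lie in the $-1$ and $+1$ eigenspaces of $\gamma(x)$, respectively. The first is isometric to the complex vector space $(x^\perp,J)$.

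\begin{lemma}\label{lem:moments}
The matrix $G_m(u)$ depends only on the moments of $e^u$ of degree at most $m$, and \eqref{eq:first} holds. The functional $\cL_m$ is convex. Its derivative at a smooth function $w$ is a probability measure $\mu_w$ with smooth density.
\end{lemma}

\begin{proof}
The weights of $\mathscr H_m\otimes\overline{\mathscr H_m}$ have first coordinate at most $m$. Hence the functions $p_i\overline{p_j}/|z|^{2m}$ are orthogonal to the pullbacks of spherical harmonics of degree greater than $m$.

By Schur's lemma, the average of $zz^*/|z|^2$ over $\pi^{-1}(x)$ is $2^{-k}(I+\gamma(x))$. Thus $G_1(u)=\int(I+\gamma(x))e^u\dd x$. Its eigenvalues are $\int e^u\pm|\int xe^u|$, with equal multiplicities, which gives \eqref{eq:first}.

With $d=d_m$ and $|z_j|=1$, Andr\'eief's identity reads
\begin{equation}\label{eq:andreief}
\det G_m(u)=\frac1{d!}\int_{Z^d}|\det(p_i(z_j))|^2\,e^{\sum_ju(\pi[z_j])}\dd\tau^{\otimes d}.
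\end{equation}
So $\log\det G_m$ is convex by H\"older's inequality. Moreover, $\mu_w$ is the image under $\pi$ of a marginal of the normalized integrand at $u=(n+m)w$.
\end{proof}

We shall apply the following result. We write $dd^c=\frac i{2\pi}\partial\bar\partial$.

\begin{othertheorem}[Berman {\cite[Corollary~2]{Berman}}]\label{thm:berman}
Let a compact semisimple group act transitively on a complex manifold $X$ of dimension $N$. Let $L$ be a homogeneous ample line bundle, with an invariant metric $e^{-\psi}$ of curvature $\omega_0=dd^c\psi$. Let $s_1,\dots,s_d$ be a basis of $H^0(X,K_X\otimes L)\ne0$, orthonormal for $i^{N^2}\int_Xs\wedge\overline{s'}\,e^{-\psi}$. If $\varphi$ is smooth and $\omega_0+dd^c\varphi>0$, then
\[
\frac1d\log\det\Big(i^{N^2}\int_Xs_i\wedge\overline{s_j}\,e^{-\psi-\varphi}\Big)\le-\mathcal E(\varphi).
\]
Here $\mathcal E$ is the Monge--Amp\`ere energy: $\mathcal E(0)=0$, and its derivative at $\varphi$ is the measure $(\omega_0+dd^c\varphi)^N/\int_X\omega_0^N$.
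\end{othertheorem}

We recall why this holds. Join $0$ to $\varphi$ by the bounded geodesic $\varphi_t$, which is convex and uniformly Lipschitz in $t$ and satisfies $\mathcal E(\varphi_t)=t\mathcal E(\varphi)$; see \cite{Bern15}. Let $f(t)$ be the left-hand side at $\varphi_t$. By Berndtsson's theorem \cite{Bern09} and regularization, $f$ is concave. By invariance, the Bergman measure at $t=0$ is the invariant probability measure $\tau$. Also $\mathcal E(\varphi_t)\le\int\varphi_t\dd\tau$, since $\mathcal E$ is concave along linear segments. Hence $f(1)\le f'(0^+)=-\int\dot\varphi_0\dd\tau\le-\mathcal E(\varphi)$.

\subsection{The Schouten tensor as a complex Hessian}

On $Z$, set
\[
\omega=dd^c\log|z|^2,\qquad \omega_w=\omega-dd^c(w\circ\pi).
\]
Thus $\tau=\omega^N/\int_Z\omega^N$. We identify $dd^cf$ with the Levi form of $f$. At a point $[z]$ as in \eqref{eq:pure}, consider the Hermitian form
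\[
h_w(e)=A_w(e,e)+A_w(Je,Je)
\]
on $(x^\perp,J)$. Let $\det h_w$ be its complex determinant relative to $|e|^2$.

\begin{lemma}\label{lem:levi}
Let $w$ be smooth. At each point of $Z$ there is a complex-linear map $e\mapsto\eta_e$ from $(x^\perp,J)$ to $W$ such that
\begin{equation}\label{eq:levi}
\omega_w\big(\gamma(e)z+\eta\big)=h_w(e)+|\eta-\eta_e|^2\qquad(e\perp x,\ \eta\in W).
\end{equation}
Consequently $\omega_w^N=(\det h_w)\,\omega^N$, and
\begin{equation}\label{eq:push}
\pi_*\Big(\omega_w^N\Big/\int_Z\omega^N\Big)=\nu_w .
\end{equation}
\end{lemma}

\begin{proof}
Extend $\pi$ to $\mathbb P(\Sigma)$ by \eqref{eq:pi}, and extend $w$ to $\mathbb R^{n+1}\setminus\{0\}$ as a homogeneous function of degree zero. Its Euclidean gradient at $x$ is $p=\nabla w(x)\perp x$, and its Euclidean Hessian agrees with $\nabla^2w$ on $x^\perp$. Levi forms commute with restriction to complex submanifolds. We may therefore compute along the line $z+\lambda\xi$, where $\xi=\gamma(e)z+\eta$.

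At $\lambda=0$ we have $\partial_\lambda(b\cdot\pi)=\langle\xi,\gamma(b)z\rangle$. This vanishes for $b=x$, so \eqref{eq:product} gives
\begin{equation}\label{eq:dpi}
\partial_\lambda\pi=e-iJe .
\end{equation}
Since $\gamma(p)$ interchanges the eigenspaces of $\gamma(x)$,
\[
\partial_\lambda\partial_{\bar\lambda}(p\cdot\pi)=\langle\gamma(p)\xi,\xi\rangle=2\Rea\langle\eta_e,\eta\rangle,
\]
where $\eta_e\in W$ is the projection of $\gamma(p)\gamma(e)z$ to $z^\perp$. By the chain rule,
\[
\omega_w(\xi)=|e|^2+|\eta|^2-\nabla^2w(e,e)-\nabla^2w(Je,Je)-2\Rea\langle\eta_e,\eta\rangle .
\]
By \eqref{eq:product}, $|\eta_e|^2=|p|^2|e|^2-(p\cdot e)^2-(p\cdot Je)^2$. Completing the square yields \eqref{eq:levi}. The substitution $(e,\eta)\mapsto(e,\eta-\eta_e)$ has determinant one, so $\omega_w^N=(\det h_w)\omega^N$.

The average of $\det h_w$ over $\pi^{-1}(x)$ is an $SO(n)$-invariant homogeneous polynomial of degree $k$ in $A_w(x)$. It is thus a symmetric polynomial in the eigenvalues. Changing one eigenvalue changes $h_w$ by a Hermitian form of rank one, so this polynomial is affine in each eigenvalue. Hence it is a multiple of $\sigma_k$. It equals $1$ when $2A_w=g_0$, and \eqref{eq:push} follows.
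\end{proof}

In particular, $\nu_w$ has total mass one, and $\cV(w)=-\mathcal E(-w\circ\pi)$ for the energy $\mathcal E$ of $\omega$. Hence the derivative of $\cV$ at $w$ is $\nu_w$.

Suppose that $\omega_w>0$. Apply Theorem~\ref{thm:berman} with $L=\mathcal O(n+m)$ and $\varphi=-(n+m)\,w\circ\pi$. Then $K_Z\otimes L=\mathcal O(m)$. Invariant metrics on $K_Z$ are unique up to a constant factor, so the matrix in that theorem is $G_m((n+m)w)$. Its right-hand side is $(n+m)\cV(w)$. If only $\omega_w\ge0$, we apply this to $rw$ and let $r\uparrow1$. We conclude that
\begin{equation}\label{eq:psh}
\omega_w\ge0\quad\Longrightarrow\quad\cL_m(w)\le\cV(w)\ \text{ for all }m\ge0 .
\end{equation}

\subsection{The weighted conformal action}

For an orientation-preserving M\"obius transformation $\Phi$ of $\Sn$, write
\[
\Phi^*g_0=e^{2w_\Phi}g_0,\qquad T_\Phi w=w\circ\Phi+w_\Phi .
\]
The functions $w_\Phi$ are exactly the functions $w_a+\frac12\log(1-|a|^2)$, $|a|<1$. It is classical that $E(w\circ\Phi)=E(w)$ and $\cB(T_\Phi w)=\cB(w)$; see \cite{CY95}. The next lemma is the real counterpart of the covariance of Gram determinants used in \cite{LS}.

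\begin{lemma}\label{lem:conformal}
We have $\cL_m(T_\Phi w)=\cL_m(w)$ and $\mu_{T_\Phi w}=(\Phi^{-1})_*\mu_w$. Moreover,
\begin{equation}\label{eq:zero}
\cL_m(w_\Phi)=\cV(w_\Phi)=\cB(w_\Phi)=0 .
\end{equation}
\end{lemma}

\begin{proof}
The assertions are clear for rotations. Every $\Phi$ is a rotation composed with an element $\Phi_t$ of the flow of a field $2b^\top$, where $b\in\mathbb R^{n+1}$ and $b^\top=b-(b\cdot x)x$. It suffices to treat $\Phi_t$.

The generator of $F_t=e^{t\gamma(b)}$ at $[z]\in Z$ is $\gamma(b^\top)z$. By \eqref{eq:tangent} it is tangent to $Z$, and by \eqref{eq:dpi} it projects to $2b^\top$. Thus $F_t$ preserves $Z$ and $\pi\circ F_t=\Phi_t\circ\pi$. Also
\begin{equation}\label{eq:flow}
\frac{\mathrm d}{\mathrm dt}\log|F_tz|^2=2b\cdot\Phi_t(x)=-\frac{\mathrm d}{\mathrm dt}w_{\Phi_t}(x).
\end{equation}
Write $F=F_t$ and $\Phi=\Phi_t$. Then $|Fz|^2=e^{-w_\Phi(x)}|z|^2$, so $F^*\omega=\omega_{w_\Phi}$. Since $2A_{w_\Phi}=e^{2w_\Phi}g_0$, Lemma~\ref{lem:levi} gives $F^*\tau=e^{nw_\Phi\circ\pi}\tau$. Changing variables in \eqref{eq:gram}, we obtain
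\[
G_m\big((n+m)w\big)=R\,G_m\big((n+m)T_\Phi w\big)R^*,
\]
where $R$ is the matrix of $p\mapsto p\circ F$ on $\mathscr H_m$. The trace of the generator of this action is a rotation-invariant linear function of $b$. It therefore vanishes, and $\det R=1$.

This proves the invariance of $\cL_m$, and differentiating it gives the formula for $\mu_{T_\Phi w}$. Finally, \eqref{eq:flow} gives $\frac{\mathrm d}{\mathrm dt}\cV(w_{\Phi_t})=-2\int(b\cdot\Phi_t)\,e^{nw_{\Phi_t}}\dd x=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonlinear}]
If $e,e'$ are $g_0$-orthonormal, the sectional curvature of $e^{2w}g_0$ on their plane is $e^{-2w}(A_w(e,e)+A_w(e',e'))$. Thus $h_w\ge0$, and $\omega_w\ge0$ by \eqref{eq:levi}. The assertions follow from \eqref{eq:psh} and \eqref{eq:zero}.
\end{proof}

\subsection{Logarithmic potentials}

Assume from now on that $k\ge2$. Let $\mu=\rho\dd x$ be a probability measure with smooth density and $\int y\dd\mu(y)=0$. We call
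\[
v(x)=-\int_{\Sn}\log(1-x\cdot y)\,(\rho(y)-1)\dd y
\]
a \emph{centered potential}. It is smooth and satisfies $P_nv=(n-1)!(\rho-1)$; see \cite{Beckner} or \cite[Section~3]{GLWY}. Hence, with $E(\cdot,\cdot)$ the bilinear form of $E$,
\begin{equation}\label{eq:green}
\int f\dd\mu=\bar f+2E(f,v).
\end{equation}
The harmonic components $v_l$ of $v$ vanish for $l=0,1$. Writing $(a)_l=a(a+1)\cdots(a+l-1)$, we have
\begin{equation}\label{eq:spectral}
E(v)=\sum_{l\ge2}\frac{(n)_l}{2(l-1)!}\|v_l\|_2^2,\qquad\int|\nabla v|^2\dd x\le\frac4nE(v).
\end{equation}
Indeed, the ratio of the two quadratic forms in degree $l$ is $2\,l!/(n)_{l-1}$, which decreases in $l$. We shall use the notation
\[
t=x\cdot y,\qquad U(x)=\int\frac{\mathrm d\mu(y)}{1-t},\qquad q=|\nabla v|^2 .
\]

\begin{lemma}\label{lem:potential}
A centered potential satisfies
\begin{equation}\label{eq:pointwise}
-\Delta v=(n-2)U-(n-1),\qquad-\nabla^2v\le(U-1)g_0,\qquad q\le U-1 .
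\end{equation}
Moreover, there is a symmetric tensor $S\ge0$ such that
\begin{equation}\label{eq:cone}
A_v=\tfrac12(\tr S)g_0-S,\qquad\tr S\ge U .
\end{equation}
In particular, $\omega_{rv}\ge0$ for $0\le r\le1$.
\end{lemma}

\begin{proof}
Put $\zeta=(y-tx)/(1-t)$, so that $|\zeta|^2=\frac{1+t}{1-t}=\frac2{1-t}-1$. Since $n\ge4$, we can differentiate twice under the integral:
\[
\nabla v=\int\zeta\dd\mu(y),\qquad\nabla^2v=\int\zeta\otimes\zeta\dd\mu(y)-(U-1)g_0 .
\]
This gives the first two statements in \eqref{eq:pointwise}. Because $\mu$ is centered and $\zeta-(y-tx)=t\zeta$, we also have $\nabla v=\int t\zeta\dd\mu$. By the Cauchy--Schwarz inequality,
\[
q\le\int(1+t)\dd\mu\int\frac{t^2}{1-t}\dd\mu=U-1 .
\]

Let $S=\int\zeta\otimes\zeta\dd\mu-\nabla v\otimes\nabla v$ be the covariance of $\zeta$. Then $\tr S=2U-1-q\ge U$, and substitution in the definition of $A_v$ gives \eqref{eq:cone}. For a unit vector $e$ we get $h_v(e)=\tr S-S(e,e)-S(Je,Je)\ge0$. Thus $\omega_v\ge0$, and $\omega_{rv}=(1-r)\omega+r\omega_v\ge0$.
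\end{proof}

\begin{proposition}\label{prop:reduction}
Let $w$ be smooth. Suppose that $\mu_w$ is centered, and let $v$ be its potential. Then, for $0\le s\le1$,
\begin{equation}\label{eq:reduction}
\cB(w)-\cL_m(w)\ge E(w-v)+(2s-1)E(v)-\cV(sv).
\end{equation}
\end{proposition}

\begin{proof}
By convexity of $\cL_m$ and \eqref{eq:green},
\[
\cL_m(w)\le\cL_m(sv)+\int(w-sv)\dd\mu_w=\cL_m(sv)+\bar w+2E(w,v)-2sE(v).
\]
Lemma~\ref{lem:potential} and \eqref{eq:psh} give $\cL_m(sv)\le\cV(sv)$. It remains to substitute $2E(w,v)=E(w)+E(v)-E(w-v)$.
\end{proof}

\section{Comparison of the two energies}\label{sec:comparison}

The functional $(2s-1)E(v)-\cV(sv)$ in \eqref{eq:reduction} does not involve the order $m$. This section bounds it from below.

\begin{proposition}\label{prop:comparison}
For every even $n\ge4$ there are $s\in(\frac12,1]$, $c>0$ and $C\ge0$, depending only on $n$, such that every centered potential satisfies
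\begin{equation}\label{eq:comparison}
(2s-1)E(v)-\cV(sv)\ge cE(v)-C .
\end{equation}
One can take $C=0$ if $n=4$, if $n=6$, or if $n$ exceeds an absolute constant.
\end{proposition}

\subsection{An upper bound for the nonlinear energy}

For $0\le r\le1$, set
\[
X=1+2r(U-1),\qquad X_0=1+\frac r{k-1}.
\]
By \eqref{eq:pointwise},
\begin{equation}\label{eq:X}
X-X_0=-\frac r{k-1}\Delta v,\qquad X_0^{k-1}\le e^r,\qquad X-r^2q\ge1 .
\end{equation}

\begin{lemma}\label{lem:second}
For a centered potential and $0\le s\le1$,
\begin{equation}\label{eq:second}
\cV(sv)\le\int_0^s(s-r)\int_{\Sn}q\,(X-r^2q)^{k-1}\dd x\dd r .
\end{equation}
\end{lemma}

\begin{proof}
The function $\phi(r)=\cV(rv)$ has $\phi(0)=0$ and $\phi'(0)=\bar v=0$. Write $\tilde v=v\circ\pi$. By \eqref{eq:push} and Stokes' theorem,
\[
\phi''(r)\int_Z\omega^N=N\int_Z\mathrm d\tilde v\wedge d^c\tilde v\wedge\omega_{rv}^{N-1}.
\]
Put $p=\nabla v$. By \eqref{eq:dpi}, the Hermitian form of $\mathrm d\tilde v\wedge d^c\tilde v$ is $(p\cdot e)^2+(p\cdot Je)^2$. It depends only on $e$, and has rank one where $p\ne0$. At such points, \eqref{eq:levi} gives
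\[
N\,\mathrm d\tilde v\wedge d^c\tilde v\wedge\omega_{rv}^{N-1}=q\,\det\big(h_{rv}|_{\{p,Jp\}^\perp}\big)\,\omega^N .
\]
For a unit vector $e$ orthogonal to $p$ and $Jp$, Lemma~\ref{lem:potential} gives
\[
0\le h_{rv}(e)=1-r^2q-r\big(\nabla^2v(e,e)+\nabla^2v(Je,Je)\big)\le X-r^2q .
\]
The restricted determinant has size $k-1$. Taylor's formula now yields \eqref{eq:second}.
\end{proof}

\subsection{Dimensions four and six}

In the next lemma and its proof, all operations refer to $g=e^{2w}g_0$, and $\mathrm dV=e^{nw}\dd x$. We write $A=A_w$ and $\sJ=\tr A$, and $A^\circ$ denotes the trace-free part. The four-dimensional identity is well known; see \cite{CGY}.

\begin{lemma}\label{lem:identity}
For every smooth $w$,
\begin{align}
\cB(w)-\cV(w)&=\frac19\int|A^\circ|^2\dd V&&(n=4),\label{eq:id4}\\
\cB(w)-\cV(w)&=\frac1{240}\int\Big(|\nabla\sJ|^2+\frac{44}5\,\sJ|A^\circ|^2-\frac{84}5\tr(A^\circ)^3\Big)\dd V&&(n=6).\label{eq:id6}
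\end{align}
\end{lemma}

\begin{proof}
The derivative of $\cB$ is $Q_n\dd V/(n-1)!$, where $Q_n$ is Branson's $Q$-curvature. For conformally flat metrics it is given by
\begin{align*}
Q_4&=-\Delta\sJ+4\sigma_2(A),\\
Q_6&=\Delta^2\sJ-4\Delta(\sJ^2)+4\Delta|A|^2+8\dv(A\nabla\sJ)+48\sigma_3(A);
\end{align*}
see \cite{Branson,GP,Juhl}. The derivative of $\cV$ is $\frac46\sigma_2(A)\dd V$ for $n=4$ and $\frac{48}{120}\sigma_3(A)\dd V$ for $n=6$.

Under a variation $\dot w=f$ we have $\dot A=-\nabla^2f$ and $\dot\sJ=-2f\sJ-\Delta f$. Recall also that $\dv A=\mathrm d\sJ$. For $n=4$ the gradient of $\int\sJ^2\dd V$ is $-2\Delta\sJ$. For $n=6$ the gradients of $\int|\nabla\sJ|^2\dd V$, $\int\sJ^3\dd V$ and $\int\sJ|A|^2\dd V$ are, respectively,
\[
2\Delta^2\sJ+2\Delta(\sJ^2),\qquad-3\Delta(\sJ^2),\qquad-\Delta|A|^2-2\dv(A\nabla\sJ)-\Delta(\sJ^2).
\]
Thus $\cB-\cV$ differs by a constant from
\[
\frac1{12}\int\sJ^2\dd V\quad(n=4),\qquad\frac1{240}\int\big(|\nabla\sJ|^2+6\sJ^3-8\sJ|A|^2\big)\dd V\quad(n=6).
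\]
In dimensions four and six, respectively,
\begin{equation}\label{eq:newton}
\sigma_2(A)=\frac38\sJ^2-\frac12|A^\circ|^2,\qquad
\sigma_3(A)=\frac5{54}\sJ^3-\frac13\sJ|A^\circ|^2+\frac13\tr(A^\circ)^3 .
\end{equation}
The integral $\int\sigma_k(A)\dd V$ does not depend on $w$, since $\nu_w$ has mass one. Eliminating $\sJ^k$ by \eqref{eq:newton} gives \eqref{eq:id4} and \eqref{eq:id6} up to constants. Both sides vanish at $w=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:comparison} for $n=4,6$]
Take $s=1$ and put $\cR(v)=E(v)-\cV(v)$. We return to the metric $g_0$. Below, $c$ and $C$ denote positive constants depending only on $n$. By \eqref{eq:cone},
\begin{equation}\label{eq:theta}
\theta:=\tr A_v=k-\Delta v-(k-1)q=(k-1)\tr S\ge U\ge1 .
\end{equation}

\emph{Step 1: Positivity.}
We have $A_v^\circ=\frac1n(\tr S)g_0-S$ with $S\ge0$. Hence $|A_v^\circ|\le\theta$. For $n=6$, every eigenvalue of $A_v^\circ$ is at most $\theta/12$, so
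\[
\frac{44}5\,\theta|A_v^\circ|^2-\frac{84}5\tr(A_v^\circ)^3\ge\frac{37}5\,\theta|A_v^\circ|^2 .
\]
The terms without derivatives in \eqref{eq:id4} and \eqref{eq:id6} are homogeneous of degree $k$ in $A$. Their integrals are therefore the same when computed with $g_0$ and $\mathrm dx$. In both dimensions we obtain
\begin{equation}\label{eq:R}
\cR(v)\ge c\int\theta^{k-2}|A_v^\circ|^2\dd x\ge0 .
\end{equation}

\emph{Step 2: Coercivity.}
Integrating \eqref{eq:newton} and using \eqref{eq:R}, we find
\begin{equation}\label{eq:thetak}
\int\theta^k\dd x\le k^k+C\cR(v).
\end{equation}
By \eqref{eq:second} and $q\le U\le\theta$, we have $\cV(v)\le C\int\theta^k\dd x$. Hence $E(v)\le C(1+\cR(v))$.

\emph{Step 3: Compactness.}
Suppose that $\cR(v_i)/E(v_i)\to0$ for a sequence of nonzero centered potentials. By Step~2, $E(v_i)$ is bounded and $\cR(v_i)\to0$. After passing to a subsequence, $v_i\to v$ weakly in $H^k$ and strongly in $H^1$. Since $-\log(1-t)\ge-\log2$, the $v_i$ are uniformly bounded below. Thus $e^{-v_i}\to e^{-v}$ in $L^2$, and by \eqref{eq:R},
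\[
(\nabla^2e^{-v_i})^\circ=e^{-v_i}A_{v_i}^\circ\longrightarrow0\quad\text{in }L^2 .
\]
It follows that $e^{-v}=\alpha-a\cdot x$ is affine. Then $v$ is a strictly increasing function of $a\cdot x$, and it is orthogonal to all affine functions. This forces $a=0$ and $v=0$. In particular, $\int q_i\dd x\to0$ and $\int\theta_i\dd x\to k$.

For $k=2,3$ and $\theta\ge0$ one has $|\theta-k|^k\le\theta^k-k^k-k^k(\theta-k)$. So \eqref{eq:thetak} implies $\theta_i\to k$ in $L^k$. Since $0\le q_i\le\theta_i$, we get $q_i\to0$ in $L^k$. By \eqref{eq:theta}, also $\Delta v_i\to0$ in $L^k$.

Now \eqref{eq:X}, \eqref{eq:second} and H\"older's inequality give
\[
\cV(v_i)\le\int_0^1(1-r)e^r\dd r\int q_i\dd x+o(1)\|q_i\|_k\le\big(e-2+o(1)\big)E(v_i).
\]
Here we used \eqref{eq:spectral} and the Sobolev inequality $\|q_i\|_k=\|\nabla v_i\|_n^2\le CE(v_i)$. Since $e-2<1$, this contradicts the choice of the sequence. Therefore $\cR(v)\ge cE(v)$ for all centered potentials.
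\end{proof}

\subsection{Dimensions eight and higher}

For a centered measure, $(1+t)\dd\mu(y)$ is again a probability measure. The weight $1+t$ is the first Fej\'er polynomial, which serves in \cite{LS} to bound the mass of caps. Here we use it in Jensen's inequality.

\begin{lemma}\label{lem:rellich}
Let $k\ge4$, and let $v$ be a centered potential. For integers $0\le j\le k-2$,
\begin{equation}\label{eq:rellich}
\int(\Delta v)^2U^j\dd x\le192\Big(\frac k{k-j}\Big)^{5/2}E(v).
\end{equation}
For the highest power, we have more precisely
\begin{equation}\label{eq:top}
\frac1{(n-2)^2}\int(\Delta v)^2U^{k-2}\dd x\le6\sqrt{k-1}\,E(v).
\end{equation}
\end{lemma}

\begin{proof}
Since $U=\int(1-t^2)^{-1}(1+t)\dd\mu(y)$, Jensen's inequality gives
\begin{equation}\label{eq:jensen}
U^j\le\int\frac{1+t}{(1-t^2)^j}\dd\mu(y)\le2\int\frac{\mathrm d\mu(y)}{(1-t^2)^j}.
\end{equation}
The sharp Hardy--Rellich inequality \cite{Herbst,Yafaev} states that, for $0\le j<k$ and $F\in\dot H^j(\mathbb R^n)$,
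\[
\int_{\mathbb R^n}\frac{F^2}{|\xi|^{2j}}\dd\xi\le\frac{\Gamma(\frac{k-j}2)^2}{4^j\,\Gamma(\frac{k+j}2)^2}\int_{\mathbb R^n}F(-\Delta)^jF\dd\xi .
\]
Transfer it to $\Sn$ by stereographic projection with pole $y$. The weight becomes $(1-t^2)^{-j}$. The operator becomes the conformal operator with eigenvalues $\Gamma(l+k+j)/\Gamma(l+k-j)$. Put $\Lambda(a)=\Gamma(\frac{a+1}2)/\Gamma(\frac a2)$. By the duplication formula, the result is
\begin{equation}\label{eq:hr}
\int\frac{f^2}{(1-t^2)^j}\dd x\le\frac{\Lambda(k+j)}{\Lambda(k-j)}\sum_{l\ge0}\frac{(k+j)_l}{(k-j)_l}\|f_l\|_2^2 .
\end{equation}

Take $f=\Delta v$. Each factor $\frac{k+j+i}{k-j+i}$ increases with $j$. Hence, for $l\ge2$ and $j\le k-2$,
\[
\frac{(k+j)_l}{(k-j)_l}\le\frac{(k+j)_2}{(k-j)_2}\cdot\frac6{(n-2)(n-1)}\cdot\frac{(n-2)_l}{(l+1)!}.
\]
Furthermore,
\[
l^2(l+n-1)^2\,\frac{(n-2)_l}{(l+1)!}\cdot\frac{2(l-1)!}{(n)_l}
=2(n-2)(n-1)\frac{l(l+n-1)}{(l+1)(l+n-2)},
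\]
and the last fraction is at most one. Combining these bounds with \eqref{eq:spectral}, \eqref{eq:jensen} and \eqref{eq:hr}, we obtain
\[
\int(\Delta v)^2U^j\dd x\le24\,\frac{\Lambda(k+j)}{\Lambda(k-j)}\,\frac{(k+j)_2}{(k-j)_2}\,E(v).
\]

The function $\Lambda$ is increasing, and $\Lambda(a)\Lambda(a+1)=a/2$. Hence $\frac{a-1}2\le\Lambda(a)^2\le\frac a2$ for $a>1$. The two ratios above are therefore at most $2(\frac k{k-j})^{1/2}$ and $4(\frac k{k-j})^2$, which proves \eqref{eq:rellich}. For $j=k-2$ we use $\Lambda(2)=\sqrt\pi/2$. The left-hand side of \eqref{eq:top} is then at most $\frac8{\sqrt\pi}\frac{n-1}{n-2}\sqrt{k-1}\,E(v)$, and $\frac8{\sqrt\pi}\cdot\frac76<6$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:comparison} for $n\ge8$]
\emph{Step 1: All $k\ge4$, with an additive constant.}
In this step $C$ depends only on $n$. Since $q\le U-1$, expanding the power and maximizing the leading term in $q$ gives
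\begin{align*}
q(X-r^2q)^{k-1}&\le q\big(2r(U-1)-r^2q\big)^{k-1}+CU^{k-1}\\
&\le\frac{(k-1)^{k-1}}{k^k}\,2^kr^{k-2}(U-1)^k+CU^{k-1}.
\end{align*}
By \eqref{eq:pointwise}, $(U-1)^k\le(n-2)^{-2}(\Delta v)^2U^{k-2}+CU^{k-1}$. By Jensen's inequality, $\int U^{k-1}\dd x\le\int(1-t)^{1-k}\dd x<\infty$.

Choose $s=\frac k{2(k-1)}$. Then $2s-1=\frac1{k-1}$, and
\[
\frac{(k-1)^{k-1}}{k^k}\int_0^s(s-r)2^kr^{k-2}\dd r=\frac1{k(k-1)^2}.
\]
Hence \eqref{eq:second} and \eqref{eq:top} give
\[
(2s-1)E(v)-\cV(sv)\ge\frac1{k-1}\Big(1-\frac6{k\sqrt{k-1}}\Big)E(v)-C .
\]
The coefficient of $E(v)$ is positive, since $k\sqrt{k-1}\ge4\sqrt3>6$.

\emph{Step 2: Large $k$, with no additive constant.}
In this step $C$ denotes absolute constants. Put $Y=X-r^2q$. If $Y>X_0$, then $r^2q\le X-X_0$, and so
\[
q(Y^{k-1}-X_0^{k-1})\le r^{-2}(X-X_0)(X^{k-1}-X_0^{k-1}).
\]
This also holds when $Y\le X_0$, because the right-hand side is nonnegative. By \eqref{eq:X},
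\[
qY^{k-1}\le e\,q+\frac e{(k-1)^2}(\Delta v)^2\sum_{j=0}^{k-2}X^j .
\]
Thus \eqref{eq:second} and \eqref{eq:spectral} give
\begin{equation}\label{eq:large}
\cV(sv)\le\frac CkE(v)+\frac C{k^2}\sum_{j=0}^{k-2}\int(\Delta v)^2\int_0^s(s-r)X^j\dd r\dd x .
\end{equation}

Let $s=\frac12+\frac\kappa k$, where $0<\kappa\le\frac k2$. We have $X=(1-2r)+2rU$. On $[0,\frac12]$, expand $X^j$ by the binomial theorem and evaluate the beta integrals. On $[\frac12,s]$, use $X^j\le(2s)^kU^j\le e^{2\kappa}U^j$. This yields
\begin{equation}\label{eq:beta}
\begin{aligned}
\int_0^s(s-r)X^j\dd r\le{}&\frac14\sum_{i=0}^j\frac{j-i+1}{(j+1)(j+2)}U^i\\
&+\frac\kappa{2k(j+1)}\sum_{i=0}^jU^i+\frac{\kappa^2e^{2\kappa}}{2k^2}U^j .
\end{aligned}
\end{equation}

Put $b_i=\frac k{k-i}$. We claim that, for $j\le k-2$,
\[
\sum_{i=0}^j\frac{j-i+1}{(j+1)(j+2)}\,b_i^{5/2}\le Cb_j^{1/2},\qquad
\frac1{j+1}\sum_{i=0}^jb_i^{5/2}\le Cb_j^{3/2}.
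\]
For $j\le k/2$ this follows from $1\le b_i\le2$. For $j>k/2$ it follows from $j-i+1\le k-i$ and from the bound $\sum_{i\le j}(k-i)^{-\alpha}\le C(k-j)^{1-\alpha}$, with $\alpha=\frac32$ and $\alpha=\frac52$. Moreover,
\[
\sum_{j=0}^{k-2}b_j^{1/2}\le Ck,\qquad\sum_{j=0}^{k-2}b_j^{3/2}\le Ck^{3/2},\qquad\sum_{j=0}^{k-2}b_j^{5/2}\le Ck^{5/2}.
\]
Insert \eqref{eq:beta} in \eqref{eq:large} and apply \eqref{eq:rellich}. We obtain an absolute constant $C_*$, independent of both $\kappa$ and $k$, such that
\[
\cV(sv)\le\frac{C_*}k\Big(1+\frac{\kappa+\kappa^2e^{2\kappa}}{\sqrt k}\Big)E(v).
\]
Fix $\kappa=C_*$. For all sufficiently large $k$ the right-hand side is at most $\frac{3C_*}{2k}E(v)$, while $2s-1=\frac{2C_*}k$. This proves \eqref{eq:comparison} with $c=\frac{C_*}{2k}$ and no additive constant.
\end{proof}

\section{Proof of the main inequalities}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:stability}]
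First let $w$ be smooth. By Hersch's centering lemma \cite{Hersch} and Lemma~\ref{lem:conformal}, there is a M\"obius transformation $\Phi$ such that $\mu_{w'}$ is centered, where $w'=T_\Phi w$. Let $v$ be its potential. Conformal invariance and Propositions~\ref{prop:reduction} and~\ref{prop:comparison} give
\[
\cB(w)-\cL_m(w)=\cB(w')-\cL_m(w')\ge E(w'-v)+cE(v)-C\ge\frac c{1+c}E(w')-C .
\]
Since $w_\Phi\circ\Phi^{-1}=-w_{\Phi^{-1}}$, we have $E(w')=E(w-w_{\Phi^{-1}})=E(w-w_a)$ for some $|a|<1$. This proves \eqref{eq:stability} for smooth $w$, with constants independent of $m$.

By Theorem~\ref{thm:beckner}, the map $u\mapsto e^u$ is continuous from $H^k$ to $L^1$. Both sides of \eqref{eq:stability} are therefore continuous on $H^k$, and the general case follows by density.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The inequalities follow from Theorem~\ref{thm:stability} with $w=u/(n+m)$. By \eqref{eq:zero}, the functions \eqref{eq:extremals} give equality in \eqref{eq:main} in every even dimension. We have $E(w_a)\to\infty$ as $|a|\to1$, because $\log(1-a\cdot x)\notin H^k$ when $|a|=1$. Hence no smaller coefficient is possible, even with an additive constant.

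For the same reason, the infimum in \eqref{eq:stability} is attained. When $C_n=0$, equality in \eqref{eq:main} therefore gives $E(w-w_a)=0$ for some $|a|<1$. Thus $u$ has the form \eqref{eq:extremals}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:process}]
By \eqref{eq:andreief} and \eqref{eq:main}, for every $\lambda>0$,
\[
\mathbb E\exp\Big(\lambda\sum_j\big(u(x_j)-\bar u\big)\Big)\le\exp\Big(\frac{d_m\lambda^2E(u)}{n+m}\Big).
\]
Apply Markov's inequality with $\lambda=(n+m)t/(2E(u))$.
\end{proof}

\begin{remark}\label{rem:low}
For $1\le m\le n$, the argument of Li and Sun \cite{LS} removes the additive constant in every even dimension. Choose $\Phi$ to minimize the integral of $e^{u\circ\Phi+(n+m)w_\Phi}$. This density is then centered, so by Lemma~\ref{lem:conformal} we may assume that $e^u$ is centered. The arithmetic--geometric mean inequality and the main theorem of \cite{GLWY} give $\Psi_m(u)\le\log\int e^u\dd x\le\bar u+\frac1{2n}E(u)$. Thus, in even dimensions, \eqref{eq:main} remains undecided only for $8\le n<n_0$ and $m>n$.
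\end{remark}

\end{document}
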